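\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Syzygies of invariants of reductive groups]
{Syzygies of invariants of reductive groups\\ and the center of $U(\mathfrak{sl}_2\ltimes L(n))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

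\begin{abstract}
We extend the degree bounds of Derksen and of Chardin and Symonds for syzygies of
invariants from finite groups to all reductive groups. The dimension of the
representation does not enter the bound. For systems of binary forms of order at most
$n$ and each fixed $i\geq 1$, we deduce that the largest degree of a minimal $i$-th
syzygy has order of magnitude $n\log n$. The results apply to the radical part of the
center and to the universal modules of generalized Takiff algebras.
\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

The ground field is $\C$ throughout. Let $\g$ be a semi-simple Lie algebra and $\rr$ a
finite-dimensional $\g$-module. The semi-direct product $\LL=\g\ltimes\rr$, with $\rr$
abelian, is a \emph{generalized Takiff algebra}. The basic examples are the conformal
Galilei algebras $\LL^n=\mathfrak{sl}_2\ltimes L(n)$, where $L(n)$ is the space of
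binary forms of order $n$.

Mazorchuk and Mr{\dj}en \cite{MM20,MM21} study $\g$-Harish-Chandra modules for $\LL$
by means of the radical part $\Sym(\rr)^\g$ of the center of $U(\LL)$ and the universal
modules $Q(0,\chi)=\Sym(\rr)/\mathbf m_\chi\Sym(\rr)$. For $\LL^4$, the algebra
$\Sym(\rr)^\g$ is polynomial and $\Sym(\rr)$ is free over it. They observe that both
properties fail for $\LL^5$ and $\LL^6$, where relations appear in degrees $36$ and $30$,
and they point to the underlying problem of classical invariant theory as an obstacle
to going further. In this paper we bound the degrees of all such relations,
and of the higher syzygies, for every reductive group.

Let $G$ be a reductive group, $V$ a $G$-module, $S=\Sym(V)$ and $R=S^G$. Write
$\beta(V)$ for the largest degree of a minimal generator of $R$, and $\beta^i(V)$ for
the largest degree of a minimal $i$-th syzygy, so that $\beta^1(V)$ measures the
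relations. The following is known.
\begin{itemize}
\item Derksen \cite{De04} proved that $\beta^i(V)\leq(\dim R+i)\beta(V)$.
\item For \emph{finite} $G$ the factor $\dim R$ is unnecessary. Derksen proved
$\beta^1(V)\leq 2|G|$. Chardin and Symonds \cite{CS16} proved
$\beta^i(V)\leq(i+1)\tau+2i$, where $\tau$ is the top degree of $S/SR_+$.
\item Polarization, as used by Snowden \cite{Sn14} for finite groups, also removes the
dependence on $\dim R$. If the weights of $V$ have norm at most $n$, it replaces
$\dim R$ by a quantity of order $(i+1)n^{\dim G}$.
\end{itemize}
The arguments for finite groups use that $S/SR_+$ is finite-dimensional, which fails for
most representations of infinite groups.

Our main result, Theorem~\ref{thm:main}, shows that a bounded set of isotypic components
of $S/SR_+$ is enough. If the weights of $V$ have norm at most $n$, then
\[ \beta^i(V)\leq (i+1)\tau+i(\dim G+2), \]
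where $\tau$ is the largest degree in which $S/SR_+$ contains a simple module with
weights of norm at most $C(i+1)n$, and $C$ depends only on $G$. For finite $G$ this is
exactly the bound of \cite{CS16}. The theorem covers modules of covariants as well.
It implies that, for a fixed group, bounding syzygies and bounding generators are the
same problem up to constants, see Corollary~\ref{cor:uniform}.

For binary forms of order at most $n$, Jordan's bound $n^6$ for generators
\cite{Jo,DK97} and the results listed above bound the relations by $O(n^7)$ for one form
and by $O(n^9)$ for a system. We show in Theorem~\ref{thm:binary} that the true
order of magnitude for systems is $n\log n$, for the relations and for the syzygies of
each fixed level. Corollary~\ref{cor:takiff} gives the consequences for $\LL$.

The main tool is a truncation of the diagonal bimodule of the category of
$G$-equivariant $S$-modules whose regularity is at most $\dim G$, see
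Proposition~\ref{prop:diag}. We construct it on a compactification of $G$, by the
Kempf--Weyman technique \cite{We03}. Kernels obtained by compactifying a group action
appear in \cite{BDF17}, and bounded windows of weights in \cite{SV17}, in both cases for
the study of derived categories. Once the truncation is available, the homological
induction follows the pattern of \cite{CS16}.

The application to binary forms also needs a sharp estimate for generators,
Proposition~\ref{prop:gen}. Its proof is combinatorial, does not use the other
sections, and is postponed to Section~\ref{s5}. It builds on ideas of Gordan, Jordan,
Stroh and Young, which we identify where they are used.

\section{Notation and preliminaries}\label{s2}

\subsection{Norms}

Let $G$ be a reductive group, possibly disconnected, with identity component $G^\circ$
and dimension $c$. The letter $C$ denotes positive constants which depend only on $G$.
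Its value may change from one occurrence to the next.

Fix a maximal torus $T\subseteq G^\circ$ with Weyl group $W$, and opposite maximal
unipotent subgroups $U,U^-$ normalized by $T$. Let $\alpha_1,\dots,\alpha_l$ be the simple
roots, $2\rho$ the sum of the positive roots, and $z_1,\dots,z_k$ a basis of the
character group of $G^\circ$. Let $\|\cdot\|$ be the $W$-invariant norm on weights with
unit ball
\[ \mathcal P=\operatorname{conv}(W\cdot 2\rho)+[-z_1,z_1]+\dots+[-z_k,z_k]. \]
The norm $\|E\|$ of a $G^\circ$-module $E$ is the supremum of the norms of its weights.
For a rational $G^\circ$-module $M$, let $M_{[N]}$ be the sum of its simple submodules
of norm at most $N$. The functor $M\mapsto M_{[N]}$ is exact, and
\begin{equation}\label{eq:tens}
(E\otimes M)_{[N]}\subseteq E\otimes M_{[N+\|E\|]} .
\end{equation}

\subsection{Invariants and syzygies}

Let $V$ be a finite-dimensional $G$-module, $S=\Sym(V)$, $R=S^G$ and $I=SR_+$.
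Choose minimal homogeneous generators $f_1,\dots,f_m$ of $R$, and let $P$ be the graded
polynomial algebra on them. Then $\beta(V)=\max_j\deg f_j$, and $\beta^i(V)$ is the top
degree of $\Tor_i^P(R,\C)$. Put
\[ \beta_G(n)=\sup_{\|V\|\leq n}\beta(V),\qquad \beta^i_G(n)=\sup_{\|V\|\leq n}\beta^i(V). \]
The number $\beta_G(n)$ is finite by Weyl's polarization theorem.
Finally, let $\tau_V(N)$ be the top degree of $(S/I)_{[N]}$. It is finite, since each
$G^\circ$-isotypic component of $S$ is a finitely generated $R$-module.

\begin{lemma}\label{lem:tau}
If $\|V\|\leq N$, then $\beta(V)-1\leq\tau_V(N)<\beta_G(CN)$.
\end{lemma}
\begin{proof}
The space $R_d$ is the image of $(V\otimes S_{d-1})^G$. If $d-1>\tau_V(N)$, then
\eqref{eq:tens} shows that it lies in $(VI)^G=R_+^2$. This is the first inequality.

A simple $G$-module $E$ with $E_{[N]}\neq0$ has norm at most $CN$. The $R$-module
$(S\otimes E^*)^G$ is the part of $\Sym(V\oplus E^*)^G$ which is linear in $E^*$.
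It is therefore generated in degrees less than $\beta(V\oplus E^*)$, which gives the
second inequality.
\end{proof}

\section{Syzygies for reductive groups}\label{s3}

In Subsections~\ref{s3.1}--\ref{s3.3} we assume that $G$ is connected.

\subsection{The diagonal bimodule}\label{s3.1}

Let $\cD=S\otimes\C[G]$ be the space of regular maps $\phi\colon G\to S$. It is a graded
$S$-$S$-bimodule with a compatible action of $G\times G$, given by
\[ (s\phi)(g)=s\,\phi(g),\qquad (\phi s)(g)=\phi(g)\,(gs),\qquad
((a,b)\phi)(g)=a\,\phi(a^{-1}gb). \]
It is free over $S$ on either side, with space of generators $\C[G]$. For a
$G$-equivariant $S$-module $M$, evaluation at $g=1$ identifies
$(\cD\otimes_SM)^{1\times G}$ with $M$.

Let $\C[G]_N$ be the span of the matrix coefficients of all modules of norm at most $N$.
Then $\cD_{[N]}$ equals $\C[G]_N\cdot S$ for the first copy of $G$, and
$S\cdot\C[G]_N$ for the second.

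\begin{proposition}\label{prop:diag}
There is a constant $C_0$, depending only on $G$, with the following property.
Let $n\geq1$ and $N\geq C_0n$ be integers, and let $\|V\|\leq n$. Then $\cD$ has a
graded $G\times G$-stable subbimodule $\cW$ such that:
\begin{enumerate}[(a)]
\item $\cW_{[N]}=\cD_{[N]}$, for each of the two copies of $G$;
\item the space $Y_b=\Tor_b^{S\otimes S}(\cW,\C)$ lives in degrees at most $b+c$, and has
norm at most $N+2(b+c)n$ for each copy of $G$.
\end{enumerate}
\end{proposition}

\subsection{An effective vanishing lemma}\label{s3.2}

The group $G$ has an isogeny onto $G_1=G_{\mathrm{ad}}\times(\C^\times)^k$. Let $T_1$ be
the image of $T$. Let $X_0$ be the product of the wonderful compactification of
$G_{\mathrm{ad}}$ and $(\mathbb P^1)^k$. We recall the following facts from \cite{DP83}
and \cite[Section~6.1]{BK05}.
\begin{itemize}
\item The projective $G\times G$-variety $X_0$ has an open subset
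$X_0^\circ=U^-\times\Theta_0\times U$ whose translates cover $X_0$. Here
$\Theta_0=\mathbb A^l\times(\mathbb P^1)^k$ is a toric variety for $T_1$.
\item The variety $\Theta_0$ is covered by affine spaces, called \emph{charts}, indexed by
the dominant vertices $\lambda=2\rho\pm z_1\pm\dots\pm z_k$ of $\mathcal P$. The coordinates
$t_1,\dots,t_{l+k}$ on the chart $\lambda$ are the characters $\alpha_j^{-1}$ and $z_j^{\mp1}$.
\item There is an ample $G\times G$-stable invertible sheaf $\cL$ of rational functions,
equal to the structure sheaf on $G_1$, which is generated over the chart $\lambda$ by the
function $s_\lambda(u^-tu)=\lambda(t)$.
\end{itemize}

Let $\cF$ be a $G\times G$-equivariant coherent sheaf on $X_0$. On $X_0^\circ$ it is the
pullback of its restriction to $\Theta_0$. Let $\cF_\lambda$ be the module of sections of
this restriction on the chart $\lambda$. Equivalently, $\cF_\lambda$ consists of the
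$U^-\times U$-invariant sections of $\cF$ over that chart. It is a $\C[t]$-module graded
by characters of $T\times T$. We say that $\cF$ is \emph{$M$-bounded} if, for every $\lambda$,
all weights $(\mu_1,\mu_2)$ of $\Tor_*^{\C[t]}(\cF_\lambda,\C)$ satisfy
$\|\mu_1\|,\|\mu_2\|\leq M$. The diagonal of $T\times T$ acts trivially on $\Theta_0$.
Hence, in this case,
\begin{equation}\label{eq:diagwt}
\|\mu_1+\mu_2\|\leq 2M\quad\text{for every weight $(\mu_1,\mu_2)$ of }\cF_\lambda\, s_\lambda^N
\text{ and every }N.
\end{equation}

\begin{lemma}\label{lem:vanish}
If $\cF$ is torsion-free and $M$-bounded, with $M\geq1$, then
$H^j(X_0,\cF\otimes\cL^N)=0$ for all $j>0$ and $N\geq CM$.
\end{lemma}
\begin{proof}
We first show that $\cF\otimes\cL^N$ is globally generated for $N\geq CM$. Let $x$ be a
homogeneous minimal generator of $\cF_\lambda$, and put $v=xs_\lambda^N$.

On another chart $\lambda'$, with coordinates $t'$, the quotient $s_\lambda/s_{\lambda'}$ is
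the product of the squares of those $t'_j$ which are inverted on the intersection of the two
charts. Write $x$ as a combination of homogeneous minimal generators of $\cF_{\lambda'}$
with Laurent monomials as coefficients, in which only these $t'_j$ have negative
exponents. Comparing weights shows that all exponents are at most $CM$ in absolute value.
So, for $N\geq CM$, the section $v$ is regular on $X_0^\circ$.

The section $v$ is $U^-\times U$-invariant, and its weight $(\mu_1,\mu_2)$ is within $M$ of
$(-N\lambda,N\lambda)$. For a simple root $\alpha$ we thus have
$p:=\langle\mu_2,\alpha^\vee\rangle\geq 2N-CM$. Apply to $v$ the $(p+1)$-st power of the
root vector of weight $-\alpha$ in the second copy of $\operatorname{Lie}G$. The result is
again $U^-\times U$-invariant, and its weight violates \eqref{eq:diagwt} once $N\geq CM$.
So the result is zero. The same argument applies to the first copy. Therefore $v$ generates
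a finite-dimensional simple module $E$ over $\operatorname{Lie}(G\times G)$. It integrates
to $G\times G$, and has norm at most $N+M$ for each copy.

The inclusion of $E$ defines a rational section of $E^*\otimes\cF\otimes\cL^N$ which is
killed by the Lie algebra, and hence is fixed by $G\times G$. It is regular on $X_0^\circ$,
and so on all translates of $X_0^\circ$. Thus $E$ consists of global sections.
Taking all $\lambda$ and $x$, we obtain an equivariant surjection
$E_0\otimes\cL^{-N_0}\to\cF$, where $N_0$ and the norms of $E_0$ are at most $CM$.

The kernel $\cF^{(1)}$ of this surjection is torsion-free. It is $CM$-bounded by the long
exact sequence of $\Tor$. Repeating the construction $c$ times gives an exact sequence
\[ 0\to\cF^{(c)}\to E_{c-1}\otimes\cL^{-N_{c-1}}\to\dots\to E_0\otimes\cL^{-N_0}\to\cF\to0 \]
with all $N_h\leq CM$. For $N\geq CM$, all $\cL^{N-N_h}$ are acyclic by Serre vanishing.
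Then $H^j(\cF\otimes\cL^N)\cong H^{j+c}(\cF^{(c)}\otimes\cL^N)=0$ for $j>0$, since
$\dim X_0=c$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:diag}}\label{s3.3}

Put $\mathbf V=V\oplus V$ and $\xi_g=\{(-gv,v):v\in V\}\subseteq\mathbf V$.
Take the closure of the image of $G$ in the product of $X_0$ and the Grassmannian of
$\mathbf V$, and let $X$ be its normalization in $\C(G)$. This is a projective
$G\times G$-variety of dimension $c$ which contains $G$ as an open subset. It comes with an
equivariant map $\pi\colon X\to X_0$ and an exact sequence of equivariant vector bundles
\[ 0\to\xi\to\mathbf V\otimes\cO_X\to\eta\to0. \]
Over $G$, we identify $\eta$ with $V\otimes\cO_G$ by $(v,v')\mapsto v+gv'$. Writing $\cL$
also for $\pi^*\cL$, we define
\[ \cW=\bigoplus_{p\geq0}H^0(X,\Sym^p\eta\otimes\cL^N)\subseteq\cD. \]

By equivariance, $\pi^{-1}(X_0^\circ)=U^-\times\Theta\times U$, where
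$\Theta=\pi^{-1}(\Theta_0)$. So $\Theta$ is a normal toric variety for $T$, proper over
$\Theta_0$. For a dominant weight $\nu$, the function $u^-tu\mapsto\nu(t)$ is a section of
$\cL^N$ on $\pi^{-1}(X_0^\circ)$ if and only if $\nu-N\lambda$ lies in the cone spanned by
the coordinates of the chart $\lambda$, for each $\lambda$. This means that $\|\nu\|\leq N$.
Since this function generates the Peter--Weyl component of $\nu$ under the Lie algebra,
we get $H^0(X,\cL^N)=\C[G]_N$.

Claim (a) follows, because $\cW$ contains both $S\cdot\C[G]_N$ and $\C[G]_N\cdot S$. We also get
$\eta\subseteq V\otimes\cL^n$, and so
\begin{equation}\label{eq:Wp}
\cW_p\subseteq S_p\otimes\C[G]_{N+pn}.
\end{equation}

Next we show that $\Sym^p\eta\otimes\cL^N$ is acyclic for $p<c$. On $\Theta$, the weight
decomposition of $V$ gives
\[ \eta|_\Theta=\bigoplus_w V_w\otimes(\cO_\Theta+w\,\cO_\Theta). \]
Hence $\Sym^p\eta|_\Theta$ is a direct sum of globally generated toric line bundles.
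The preimage of a chart is a toric variety whose fan has convex support, so these line
bundles are acyclic on it by Demazure vanishing \cite[Theorem~9.2.3]{CLS11}. Thus
$R^j\pi_*\Sym^p\eta=0$ for $j>0$.

The sheaf $\cF=\pi_*\Sym^p\eta$ is torsion-free. Each $\cF_\lambda$ is a direct sum, over
monomials in weight vectors of weights $w_1,\dots,w_p$, of the spans of the characters of $T$
lying in
\[ [0,w_1]+\dots+[0,w_p]+\operatorname{cone}(t_1,\dots,t_{l+k}). \]
Splitting these spans by cosets of the character group of $T_1$, we obtain shifted monomial
ideals whose minimal generators have norm at most $pn+C$. By the Taylor resolution, the
degrees of their $\Tor$ groups are coordinatewise maxima of generators. So $\cF$ is
$Cn$-bounded when $p<c$. Lemma~\ref{lem:vanish} now provides $C_0$ such that
$\Sym^p\eta\otimes\cL^N$ is acyclic for $p<c$ and $N\geq C_0n$.

For arbitrary $p$, tensor $\cL^N$ with the exact sequence
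\[ 0\to\Lambda^p\xi\to\Lambda^p\mathbf V\otimes\cO_X\to\Lambda^{p-1}\mathbf V\otimes\eta\to
\dots\to\Sym^p\eta\to0. \]
If $p\geq c$ and acyclicity is known below $p$, then, for $j>0$,
\[ H^j(\Sym^p\eta\otimes\cL^N)\cong H^{j+p}(\Lambda^p\xi\otimes\cL^N)=0. \]
So acyclicity holds for all $p$, and we have an acyclic resolution of
$\Lambda^p\xi\otimes\cL^N$. Its complex of global sections is the degree $p$ part of the
Koszul complex of $\cW$. Therefore
\[ (Y_b)_p\cong H^{p-b}(X,\Lambda^p\xi\otimes\cL^N), \]
which vanishes for $p>b+c$. Finally, $(Y_b)_p$ is a subquotient of
$\Lambda^b\mathbf V\otimes\cW_{p-b}$, so its norm is at most $N+2pn$ by \eqref{eq:Wp}.
This proves (b).\qed

\subsection{The degree bound}\label{s3.4}

We return to an arbitrary reductive group $G$.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $G$, with the following property. Let
$n\geq1$ and $i,N\geq0$ be integers, let $\|V\|\leq n$, and put
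$\tau=\tau_V(2N+C(i+1)n)$. Then $\Tor_i^P(S,\C)_{[N]}$ lives in degrees at most
\[ (i+1)\tau+i(\dim G+2). \]
In particular, taking $N=0$, this number bounds $\beta^i(V)$.
\end{theorem}
\begin{proof}
Let $K$ be the Koszul complex of $S$ on $f_1,\dots,f_m$, with cycles $Z_q$, boundaries
$B_q$ and homology $H_q=\Tor_q^P(S,\C)$. The modules $H_q$ are killed by $I$. Each $K_q$
is a direct sum of equivariant copies of $S$, generated in degrees at most $q\beta(V)$.

Take an integer $C_0\geq1$ as in Proposition~\ref{prop:diag} for $G^\circ$. For $0\leq q\leq i$, put
\[ N_q=N+C_0n+2(c+2)(i-q)n, \]
and let $\theta_q$ be the top degree of $(H_q)_{[N_q]}$. Choose $C$ so that
$2N_0+2cn\leq 2N+C(i+1)n$. We show by induction on $q$ that
\begin{equation}\label{eq:theta}
\theta_q\leq(q+1)\tau+q(c+2).
\end{equation}
The case $q=i$ gives the theorem.

Fix $q$, and let $\cW$ be given by Proposition~\ref{prop:diag} for $G^\circ$ and $N_q$. Let
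$F\to\cW$ be its equivariant minimal free resolution, so that $F_b=S\otimes Y_b\otimes S$.
For a graded $G^\circ$-equivariant $S$-module $M$, put
\[ \Phi(M)=(\cW\otimes_SM)^{1\times G^\circ},\qquad
\Psi_b(M)=H_b\big((\C\otimes_SF\otimes_SM)^{1\times G^\circ}\big). \]
These functors have the following properties.
\begin{enumerate}[(i)]
\item A short exact sequence of modules gives a long exact sequence for $\Psi_*$. Moreover,
$\Psi_b(M)$ is a subquotient of $(Y_b\otimes M)^{1\times G^\circ}$, and
$\Psi_0(M)=\C\otimes_S\Phi(M)$.
\item We have $\Psi_0(S)=\C$ and $\Psi_b(S)=0$ for $b>0$. Indeed, $F^{1\times G^\circ}$ is a
resolution of $\cW^{1\times G^\circ}=S$ by free left $S$-modules.
\item The natural map $\Phi(M)\to M$ is bijective on the $[N_q]$-parts. Indeed, the first
copy of $G^\circ$ commutes with the right action of $S$, and $\cW_{[N_q]}=\cD_{[N_q]}$ for
this copy.
\end{enumerate}

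Apply (i) and (ii) to the exact sequences
\[ 0\to Z_a\to K_a\to B_{a-1}\to0,\qquad 0\to B_a\to Z_a\to H_a\to0, \]
for $a=q,q-1,\dots,0$. We find that $\Psi_0(Z_q)$ has a filtration by subquotients of
$\Psi_0(K_q)$ and of the spaces $\Psi_{q+1-a}(H_a)$, where $a<q$.

The space $\Psi_0(K_q)$ lives in degrees at most $q\beta(V)\leq q(\tau+1)$, by
Lemma~\ref{lem:tau}. For $a<q$ and $b=q+1-a$, we have $b+c\leq(c+2)(q-a)$. So $Y_b$ lives in
degrees at most $(c+2)(q-a)$ and has norm at most $N_a$. Hence only $(H_a)_{[N_a]}$
contributes to $\Psi_b(H_a)$. By induction, the degrees of $\Psi_b(H_a)$ are at most
\[ \theta_a+(c+2)(q-a)\leq q\tau+q(c+2). \]
Thus $E:=\Psi_0(Z_q)$ lives in degrees at most $q\tau+q(c+2)$. By (i), its norm is at most that
of $Y_0$, that is, at most $N_q+2cn$.

By Nakayama's lemma, $\Phi(Z_q)$ is an equivariant quotient of $S\otimes E$. By (iii), the composite
$S\otimes E\to Z_q\to H_q$ is surjective on the $[N_q]$-parts. It factors through
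$(S/I)\otimes E$, and \eqref{eq:tens} gives
\[ ((S/I)\otimes E)_{[N_q]}\subseteq(S/I)_{[2N_q+2cn]}\otimes E. \]
The first factor on the right lives in degrees at most $\tau$. This proves \eqref{eq:theta}.
\end{proof}

\begin{corollary}\label{cor:uniform}
For $n\geq1$ and $i\geq1$, we have
\[ \beta^i_G(n)\leq C(i+1)\,\beta_G(C(i+1)n). \]
If $\beta_G(n)\geq2$, then also $\beta^i_G(n)>\beta_G(n)$.
\end{corollary}
\begin{proof}
The upper bound follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:tau}.

For the lower bound, choose $V$ with $\|V\|\leq n$ and $d:=\beta(V)=\beta_G(n)$. Polarizing a
generator of degree $d$ gives an indecomposable multilinear invariant $f(v_1,\dots,v_d)$.
On $e$ copies of each of its arguments, the $e^2$ invariants
\[ f_{ab}=f(v_1^{(a)},v_2^{(b)},\dots,v_d^{(b)}) \]
have distinct multidegrees, and so belong to a minimal generating set. For $e>\dim V$ they
satisfy $\det(f_{ab})=0$. A relation of degree at most $d$ does not involve generators of
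degree $d$. Hence some minimal relation has degree greater than $d$.

The algebra of invariants is Cohen--Macaulay \cite{HR74}. Its codimension is at least
$e^2-ed\dim V$, which exceeds $i$ for large $e$. The dual of its minimal resolution is again a
minimal resolution, so the top degree of $\Tor_j$ increases with $j$ up to the codimension.
The claim follows.
\end{proof}

\section{Binary forms and conformal Galilei algebras}\label{s4}

\subsection{Binary forms}

Let $G=SL_2$. Let $b(n)$ and $b^i(n)$ be the suprema of $\beta(V)$ and $\beta^i(V)$ over all
finite direct sums $V$ of modules $L(a)$ with $a\leq n$. The following estimate is proved in
Section~\ref{s5}.

\begin{proposition}\label{prop:gen}
For $n\geq2$, we have $n(\log_2n-2)\leq b(n)\leq Cn\log n$.
\end{proposition}

Combining it with Corollary~\ref{cor:uniform}, we obtain:

\begin{theorem}\label{thm:binary}
There is an absolute constant $C$ such that, for all $n\geq2$ and $i\geq1$,
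\[ n(\log_2n-2)<b^i(n)\leq C(i+1)^2\,n\log((i+1)n). \]
In particular, the relations between the joint invariants of any number of binary forms of
order at most $n$ are generated in degree $O(n\log n)$, and this order is optimal.
\end{theorem}

The covariants of $V$ are the invariants of $V\oplus L(1)$. So the upper bound also holds for
algebras of covariants, graded by degree plus order.

\subsection{Universal modules}

Let $\LL=\g\ltimes\rr$ be a generalized Takiff algebra, $G$ the simply connected group of $\g$,
and $V=\rr$. Then $R$ is the radical part of the center of $U(\LL)$. For a character $\chi$ of
$R$ with kernel $\mathbf m_\chi$, we have $Q(0,\chi)=S/\mathbf m_\chi S$. The next statement
computes the multiplicities of this module, for all $\chi$, from a single truncation. No
freeness assumption is needed.

\begin{corollary}\label{cor:takiff}
Let $E$ be a simple finite-dimensional $\g$-module and $M=\Hom_\g(E,S)$. Let $N\geq1$ be an integer
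with $\|\rr\|,\|E\|\leq N$, and put $D=2\tau_\rr(CN)+\dim\g+2$. Then both $R$ and $M$ have
presentations over $P$ in degrees at most $D$. For every $\chi$,
\[ \Hom_\g(E,Q(0,\chi))\cong M_{\leq D}\Big/\sum_j\big(f_j-\chi(f_j)\big)M_{\leq D-\deg f_j}. \]
For $\LL=\LL^n$ and $E=L(l)$, we have $D=O(h\log h)$, where $h=\max(n,l,2)$.
\end{corollary}
\begin{proof}
The first claim is Theorem~\ref{thm:main} for $i=0,1$. The last follows from Lemma~\ref{lem:tau}
and Proposition~\ref{prop:gen}.

Let $F_1\to F_0\to M\to0$ be a free presentation over $P$ in degrees at most $D$, and let
$\mathfrak m\subseteq P$ be the ideal of $\chi$. The map $M_{\leq D}\to M/\mathfrak mM$ is
surjective. An element of its kernel lifts to $(F_0)_{\leq D}$. After subtracting a
$\C$-linear combination of the defining relations, the lift lies in
\[ \mathfrak mF_0\cap(F_0)_{\leq D}=\sum_j(f_j-\chi(f_j))(F_0)_{\leq D-\deg f_j}. \]
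This gives the isomorphism.
\end{proof}

\begin{remark}
We make no attempt to optimize the constants or the dependence on $i$. The lower bound in
Theorem~\ref{thm:binary} concerns systems of forms. We do not claim that $n\log n$ is
optimal for a single form.
\end{remark}

\section{Proof of Proposition~\ref{prop:gen}}\label{s5}

In this section $G=SL_2$, and all other notation is local.

\subsection{Tensors and graphs}

A \emph{tensor} is a non-zero polynomial $\psi$ in finitely many pairs of variables
$z_i=(x_i,y_i)$ which is homogeneous of some degree $a_i$ in each $z_i$. The indices are its
\emph{slots}, and $a_i$ is the \emph{order} of the slot $i$. For a set $A$ of slots, let $a(A)$
be the sum of their orders. Let $\Delta_A$ be the operation which makes all $z_i$, $i\in A$, equal.

Put $\Omega_{ij}=\partial_{x_i}\partial_{y_j}-\partial_{y_i}\partial_{x_j}$. A \emph{graph} is a
loopless multigraph $\Gamma$ on the slots. Let $\Omega_\Gamma$ be the product of the
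$\Omega_{ij}$ over its edges, defined up to sign. We call $\Gamma$ \emph{admissible} if
$\Omega_\Gamma\psi\neq0$. Let $e(A)$ be the largest number of edges of an admissible graph on
$A$, and put $m(A)=a(A)-2e(A)$. For pairs we write $e_{ij}$ and $m_{ij}$.

By the first fundamental theorem \cite{KR84}, every $G$-map $\bigotimes_{i\in A}L(a_i)\to L(j)$
is a linear combination of maps $\Delta_A\Omega_\Gamma$. Hence $m(A)$ is the least $j$ such
that $\psi$ has a non-zero component of type $L(j)$ for the action of $G$ on the slots in $A$.
We call $A$ \emph{pure} if $e(A)=0$. Equivalently, $\psi$ is a sum of terms
$\psi'\prod_{i\in A}\ell(z_i)^{a_i}$, with $\ell$ linear and $\psi'$ a polynomial in the other
variables. The map $\Delta_A$ is injective on such tensors.

To \emph{contract} $A$ means to apply a $G$-map as above for which the result is non-zero. Then
$A$ becomes one slot of order $j$. Unless stated otherwise, we take $j=m(A)$. A contraction does
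not decrease $m$ on any set which contains $A$ or is disjoint from it.

An invariant tensor is \emph{primitive} if $m(A)>0$ for every non-empty proper set $A$ of slots.
Contractions preserve this property. A linear form on invariants of degree $d$ which kills
the decomposable ones is a symmetric invariant tensor, and its non-zero multihomogeneous
components are primitive. Conversely, a primitive tensor detects an indecomposable multilinear
invariant. So $b(n)$ is the largest number of slots of a primitive tensor with orders at most $n$.

We shall also use polynomials in auxiliary variables $\lambda_i$, $i\in A$. Call such a
polynomial \emph{legal} if its degree in each $\lambda_i$ is at most $a_i$, and put
$P_\Gamma=\prod_{ij\in\Gamma}(\lambda_j-\lambda_i)$. The substitution
$\prod\lambda_i^{p_i}\mapsto\prod\partial_{x_i}^{a_i-p_i}\partial_{y_i}^{p_i}$ turns a legal
$P_\Gamma$ into $\Omega_\Gamma\prod\partial_{x_i}^{a_i-\deg_\Gamma i}$. If $\Gamma$ is admissible
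with $e(A)$ edges, then $\Delta_A\Omega_\Gamma\psi\neq0$, and after a change of coordinates this
polynomial does not vanish at $(1,0)$. Evaluating the other variables suitably, we obtain:
\begin{itemize}
\item[$(*)$] There is a linear form $\varphi$ on legal polynomials which is non-zero on some
$P_\Gamma$ with $e(A)$ edges, and which kills every legal $P_\Gamma$ with $\Gamma$ not admissible.
\end{itemize}

Part (c) of the next lemma is a form of Jordan's lemma, see \cite{GY03}.

\begin{lemma}\label{lem:moves}
\begin{enumerate}[(a)]
\item If $k\notin A$ and $\sum_{i\in A}e_{ki}<a_k$, then $e(A\cup\{k\})\leq\sum_{i\in A}e_{ki}$.
\item Let $A,A'$ be disjoint pure sets, and let $\Gamma$ be a bipartite graph between them with
at most $e(A\cup A')$ edges. If $P_\Gamma$ is legal, then $\Gamma$ is admissible.
\item If $s=e(\{i,j,k\})\leq\min(a_i,a_j,a_k)$, then $2s\leq e_{ij}+e_{ik}+e_{jk}$.
\end{enumerate}
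\end{lemma}
\begin{proof}
We have $\Omega_{ij}\partial_{x_k}+\Omega_{jk}\partial_{x_i}+\Omega_{ki}\partial_{x_j}=0$, and the
same with $y$ in place of $x$. So, in an admissible graph in which $k$ has degree less than $a_k$,
an edge $ij$ with $i,j\neq k$ can be replaced by one of $ki$, $kj$. An admissible graph with
$\sum e_{ki}+1$ edges could thus be turned into a star centered at $k$, which is impossible.
This proves (a).

On a term $\psi'\prod_A\ell(z_i)^{a_i}\prod_{A'}\ell'(z_j)^{a_j}$, the operator $\Omega_\Gamma$
lowers the exponents and multiplies by $\det(\ell,\ell')^{|\Gamma|}$ and by a non-zero constant
depending only on $\Gamma$. So $\Delta_A\Delta_{A'}\Omega_\Gamma\psi$ depends, up to a non-zero
scalar, only on $|\Gamma|$. This proves (b).

In (c), all forms of degree $s$ are legal. Let $u$ range over the plane spanned by the differences
of $\lambda_i,\lambda_j,\lambda_k$. By $(*)$, the function $\varphi(u^s)$ is a non-zero binary form
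of degree $s$. It has zeros of multiplicities at least $s-e_{ij}$, $s-e_{ik}$ and $s-e_{jk}$ at
three distinct points. The claim follows.
\end{proof}

\subsection{Aligned sets}

Fix a slot $0$, and put $g_i=e_{0i}$ and $k_i=a_i-2g_i$. A set $F$ of other slots is
\emph{aligned} if $2g_i<\min(a_0,a_i)$ for all $i\in F$. To \emph{absorb} $i\in F$ means to
contract $\{0,i\}$ and to call the new slot $0$. This increases $a_0$ by $k_i$. By
Lemma~\ref{lem:moves}(a), the new values $g'_j$, for $j\in F\setminus\{i\}$, satisfy
\[ g_i+g'_j\leq e(\{0,i,j\})\leq g_i+g_j. \]
So the $k_j$ do not decrease, and $F\setminus\{i\}$ remains aligned.

Put $\omega(n)=n(2\log_2n+3)$. The next lemma is a weak form of Young's bound for the orders of
generating covariants, see \cite{GY03} and \cite{LO15}. The last step of our proof is Stroh's
argument for perpetuants, see \cite{KP18}.

\begin{lemma}\label{lem:young}
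If the orders in $A$ are at most $n$, then $A$ has a partition whose blocks can be simultaneously
contracted to slots of orders at most $\omega(n)$, with sum $m(A)$.
\end{lemma}
\begin{proof}
It suffices to show that, if $m(A)>\omega(n)$, then some admissible graph on $A$ with $e(A)$ edges
is disconnected. Indeed, one then takes such a graph with the largest number of components.

Replace $\psi$ by its component of type $L(m(A))$ on $A$. Now contractions inside $A$ preserve
$m(A)$. By the first fundamental theorem, it is enough to prove the claim after such contractions.
We may thus assume that $m_{ij}>n$ for all $i\neq j$ in $A$.

Then $2e_{ij}<\min(a_i,a_j)$. So $A\setminus\{0\}$ is aligned for any choice of $0\in A$. By
Lemma~\ref{lem:moves}(a), part (c) of that lemma applies to all triples. It gives
\[ 2m(\{i,j,k\})\geq m_{ij}+m_{ik}+m_{jk}. \]
Choose $0$ and $i$ with $m_{0i}$ minimal, and absorb $i$. Afterwards $k_j>n/2$ for all remaining $j$.

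Put $t=\lfloor\log_2n\rfloor+1$. Since $m(A)>\omega(n)$, at least $2t$ slots other than $0$ remain.
Absorb all of them except $t$, which we call $1,\dots,t$. Now
\[ a_0>tn/2,\qquad a_j>n/2,\qquad g_j<a_j/2-n/4\leq n/4. \]
In particular, $s:=e(A)\leq\sum g_j<a_0$, and $g_h+g_j+g_k<a_j$ for all $h,j,k$.

Put $X_j=\lambda_j-\lambda_0$. Extend $\varphi$ from $(*)$ to all forms of degree $s$ in the $X_j$,
by making it zero on illegal monomials. It then vanishes on the ideal $J$ generated by the
$X_j^{g_j+1}$.

Suppose that no admissible graph with $s$ edges is disconnected, and let
$\varnothing\neq Y\subseteq\{1,\dots,t\}$. Consider a graph $\Gamma$ with $s$ edges, each of which
joins two consecutive elements of $Y$, or joins $0$ to an element outside $Y$. If $P_\Gamma$ is
legal, then $\varphi(P_\Gamma)=0$ by assumption. Otherwise some $j$ has degree greater than $a_j$.
The edges at $j$ involve at most three of the variables, so $P_\Gamma\in J$, and again
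$\varphi(P_\Gamma)=0$.

It follows that the non-zero polynomial $\varphi((\sum\zeta_jX_j)^s)$ vanishes on each hyperplane
$\sum_{j\in Y}\zeta_j=0$. Its degree in $\zeta_1$ is therefore at least $2^{t-1}>n/2$. But this
degree is at most $g_1$, a contradiction.
\end{proof}

Put $\alpha(n)=2\omega(n)+2n(\log_2n+1)$.

\begin{lemma}\label{lem:aligned}
In a primitive tensor with orders at most $n$, an aligned set $F$ has at most $\alpha(n)$ elements.
\end{lemma}
\begin{proof}
Sort the slots of $F$ into cells, by the conditions $2^l\leq k_i<2^{l+1}$ and
$h2^l<a_i\leq(h+1)2^l$. We empty the cells in the order of increasing $l$. Take a slot $i$ in the
current cell.

Suppose that the cell contains another slot $j$ such that absorbing $i$ would not change $g_j$.
Then $e(\{0,i,j\})=g_i+g_j$. This number is less than $a_0$, and it is at most $\min(a_i,a_j)$,
because $|a_i-a_j|\leq k_i+k_j$. Lemma~\ref{lem:moves}(c) gives $m_{ij}\leq k_i+k_j$. Contract
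$\{i,j\}$ to a slot $p$, and set $p$ aside. Since $m_{0p}\geq a_0+k_i+k_j$, we have $g_p=0$ and
$a_p=k_i+k_j>0$. Later steps preserve the equality $g_p=0$.

If there is no such $j$, absorb $i$. This increases $k_j$ for all other slots $j$ in the cell.
No slot can enter the cell, since the cells with smaller $l$ are empty. So at most $2^l$
absorptions are spent on the cell, and at most $2n(\log_2n+1)$ in total.

At the end, $0$ and the slots set aside form a pure set $A$, by Lemma~\ref{lem:moves}(a). It remains
to show that $|A|\leq\omega(n)$. We combine Gordan's method with Lambert's zero-sum argument
\cite{La87}. Suppose that $|A|>\omega(n)$. The complement of $A$ has $m$ equal to $a(A)$, by
invariance. By Lemma~\ref{lem:young}, we may contract it to a set $A'$ of slots of orders at most
$\omega(n)$, with $a(A')=a(A)$. Then $A'$ is pure and $e(A\cup A')=a(A)$.

Order $A$ and $A'$. For each of the $|A|$ proper initial segments of $A$, take the shortest initial
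segment of $A'$ whose total order is at least as large. The excess is an integer in
$[0,\omega(n)-1]$, so two excesses coincide. We obtain a non-empty proper subset $B\subset A$ and a
subset $B'\subseteq A'$ with $a(B)=a(B')$. Lemma~\ref{lem:moves}(b) gives $m(B\cup B')=0$, which
contradicts primitivity.
\end{proof}

\begin{corollary}\label{cor:small}
Let $2u\leq n$. A primitive tensor with orders at most $n$ has at most $b(2u)+\alpha(n)$ slots of
order at most $u$.
\end{corollary}
\begin{proof}
Among the sets of such slots, take a maximal set $A$ with $m(A)\leq2u$. Contracting its complement
shows that $|A|\leq b(2u)$. Now contract $A$ instead, to a slot $0$. For every other slot $i$ of
order at most $u$, we have $a_0+a_i-2g_i>2u$. These slots are therefore aligned, and
Lemma~\ref{lem:aligned} applies.
\end{proof}

\subsection{A determinantal identity}

Let $F$ be a set of slots, and put $\psi_0=\psi$. For $h=1,2,\dots$, choose two unused slots
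$u_h,v_h\in F$ so that
\[ \psi_h=\Omega_{u_hv_h}^{q_h}\psi_{h-1}\neq0 \]
with $q_h$ as large as possible. Stop when fewer than two slots are left, and call the last tensor
$\phi$. Each pair $\{u_h,v_h\}$ is pure for $\phi$.

\begin{lemma}\label{lem:det}
Let $N,\varepsilon,r,T$ be positive integers with $rT\geq N+2$. Assume that the orders in $F$ lie in
$[N-\varepsilon,N]$, and that $q_h\leq N-2\varepsilon-2r-T$ for all $h$. Let $B_1,\dots,B_T$ be
$r$-element sets of indices, with all elements of $B_\gamma$ smaller than those of $B_{\gamma+1}$.
Let $H$ have the edges $u_jv_h$, for $h<j$ in the same $B_\gamma$. Then $\Omega_H\phi=0$.
\end{lemma}
\begin{proof}
For $h\in B_\gamma$, put $c_h=N-\varepsilon-r-T+\gamma$ and $c'_h=N+q_h-c_h$. Both numbers lie in
$[q_h,N-\varepsilon-r]$. Put $\xi_u=(\partial_{x_u},\partial_{y_u})$, and choose arbitrary vectors
$\ell_h\in\C^2$. Write $[\ ,\ ]$ for the determinant of two vectors.

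For $j,h\in\bigcup B_\gamma$, let $p_{jh}$ be the permanent of the $N\times N$ matrix of brackets
between two lists. The first list consists of $c_j$ copies of $\xi_{u_j}$ and $N-c_j$ copies of
$\ell_j$. The second consists of $c'_h$ copies of $\xi_{v_h}$ and $N-c'_h$ copies of $\ell_h$. The
permanent is a bilinear function of the symmetric products of the two lists. These lie in a free
module of rank $N+1$, so $\det(p_{jh})=0$.

For $j\geq h$, the entry $p_{jh}$ is divisible by $\Omega_{u_jv_h}^{q_h+c_j-c_h}$. Since
$[\ell_h,\ell_h]=0$, the entry $p_{hh}$ is a non-zero multiple of
\[ \Omega_{u_hv_h}^{q_h}\,[\xi_{u_h},\ell_h]^{c_h-q_h}\,[\ell_h,\xi_{v_h}]^{c'_h-q_h}. \]

Multiply the determinant by $\Omega_H$, and by $\Omega_{u_hv_h}^{q_h}$ for all $h\notin\bigcup B_\gamma$.
Consider the term $\prod_h p_{\sigma(h)h}$ of a permutation $\sigma\neq1$, and let $h$ be the least
index with $j=\sigma(h)\neq h$. Then $j>h$, and either $c_j>c_h$ or $u_jv_h\in H$. After the
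multiplication, the term is thus divisible by
\[ \Omega_{u_jv_h}^{q_h+1}\prod_{h'<h}\Omega_{u_{h'}v_{h'}}^{q_{h'}}, \]
and it kills $\psi$ by the choice of $q_h$. So the term of $\sigma=1$ kills $\psi$ as well, that is,
\[ \prod_{h}[\xi_{u_h},\ell_h]^{c_h-q_h}[\ell_h,\xi_{v_h}]^{c'_h-q_h}\;\Omega_H\phi=0. \]
The orders of these directional derivatives do not exceed the degrees of $\Omega_H\phi$ in the
corresponding slots. Differentiating further in the same directions, we see that $\Omega_H\phi$
vanishes whenever $z_{u_h}=z_{v_h}$ for all $h\in\bigcup B_\gamma$. Since these pairs are pure,
$\Omega_H\phi=0$.
\end{proof}

\begin{lemma}\label{lem:four}
Let $n$ be sufficiently large, and let $\psi$ be primitive with orders at most $n$. Then any set $F$
of at least $Cn\log n$ slots contains a subset $A$ with $1\leq|A|\leq4$ and $m(A)\leq n/16$.
\end{lemma}
\begin{proof}
Suppose that there is no such $A$. Put
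\[ \varepsilon=\lfloor n/128\rfloor,\qquad r=101,\qquad T=\lfloor n/100\rfloor,\qquad M=300r^2. \]
Passing to a fixed proportion of $F$, we may assume that its orders lie in $[N-\varepsilon,N]$ for some
$N\leq n$. Construct $\phi$ as above. The numbers $m_h=a_{u_h}+a_{v_h}-2q_h$ lie in $(n/16,2n]$.
Hence $q_h<N-n/32$, and Lemma~\ref{lem:det} applies. Moreover, all $u_h$ and $v_h$ have order
greater than $n/50$ in $\phi$.

Select a fixed proportion of the indices $h$ for which the $m_h$ differ by at most $n/32$. Divide
the selected pairs, in order, into \emph{batches} of $M$ pairs, ignoring a remainder. Choose a maximal
simple graph $H$, with every edge inside a batch, such that $\phi'=\Omega_H\phi\neq0$.

Within a batch, write $u\sim v$ if $\Omega_{uv}\phi'=0$. By Lemma~\ref{lem:moves}(a), this is an
equivalence relation. Its classes are unions of pairs, and are pure for $\phi'$. By maximality,
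inequivalent slots of a batch are joined in $H$. So, by Lemma~\ref{lem:det}, fewer than $T$ batches
have $r$ or more classes. We call the other batches \emph{good}.

Let $A,A'$ be distinct classes, in the same batch or not. We claim that $e(A\cup A')<2n$ for $\phi'$.
Otherwise, choose pairs $\{u_h,v_h\}\subseteq A$ and $\{u_j,v_j\}\subseteq A'$. By
Lemma~\ref{lem:moves}(b), some graph between them with $\min(m_h,m_j)-4M$ edges is admissible for
$\phi'$. For $\psi$, this gives
\[ m(\{u_h,v_h,u_j,v_j\})\leq|m_h-m_j|+8M\leq n/16, \]
contrary to our assumption.

Consequently, for $\phi'$, the union of one or two good batches has $e$ less than $E:=4r^2n$. In $\phi'$,
contract every batch and every remaining pair. The result is also obtained from $\psi$ by contractions,
since each operator applied so far acts inside one of these sets. It is therefore primitive, and its
orders are at most $2Mn$. A good batch becomes a slot of order at least
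\[ Mn/16-4M^2-2E>2E, \]
and any two such slots have $e\leq E$. Taking one of them as $0$, we see that the others are aligned.

By Lemma~\ref{lem:aligned}, there are at most $T+1+\alpha(2Mn)$ batches. Hence $|F|=O(n\log n)$, which
is a contradiction for a suitable $C$.
\end{proof}

\subsection{Completing the proof of Proposition~\ref{prop:gen}}

Let $n$ be large, and take a primitive tensor with $b(n)$ slots of orders at most $n$. Using
Lemma~\ref{lem:four}, contract sets of at most four of the original slots to slots of order at most
$n/16$, until fewer than $Cn\log n$ original slots remain. By Corollary~\ref{cor:small}, the number of
new slots is at most $b(n/8)+\alpha(n)$. Therefore
\[ b(n)\leq4\,b(n/8)+Cn\log n, \]
and the upper bound follows by induction.

The lower bound is Stroh's construction, see \cite{KP18}. Put $t=\lfloor\log_2n\rfloor+1$ and
$s=2^{t-1}-1<n$. The rule $\Delta\Omega_\Gamma\mapsto P_\Gamma$ identifies the multilinear covariants
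of order $tn-2s$ of $t$ forms of order $n$ with the translation invariant forms of degree $s$ in
$\lambda_1,\dots,\lambda_t$. The operator
\[ \prod_{\varnothing\neq Y\subseteq\{1,\dots,t-1\}}\ \sum_{j\in Y}\frac{\partial}{\partial\lambda_j} \]
is a non-zero linear form on this space, and it kills $P_\Gamma$ for every disconnected $\Gamma$. So there
is an indecomposable covariant of order at least $(t-2)n$. It is an indecomposable invariant of
$L(n)^{\oplus t}\oplus L(1)$, of degree at least $n(\log_2n-2)$.\qed

\end{document}
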